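# Surfaces that obey the fractal Weyl law

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\delta\in(0,1)$ we construct a smooth surface with hyperbolic ends whose trapped set is hyperbolic of dimension $1+2\delta$, and whose Laplacian has $\asymp T^{1+\delta}$ resonances up to frequency $T$ in a fixed strip. For small $\delta$ there are $\asymp T^\delta$ resonances in every frequency window of a fixed size. Thus the fractal Weyl upper bound is sharp for every exponent in $(0,1)$.

## 1. Introduction

Let $(X,g)$ be a complete surface which, outside a compact set, is a finite union of hyperbolic funnels. The resolvent $(\Delta_g-\frac14-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically from the upper half-plane. Its poles are the *resonances*. Their multiplicity is the rank of the residue in the variable $\lambda^2$. Counting with multiplicity, put
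$$N_{\rm loc}(T,R)=\#\{|\lambda-T|\le R\},\qquad N(T,A)=\#\{1\le \operatorname{Re}\lambda\le T,\ \operatorname{Im}\lambda\ge -A\}.$$

Let $K\subset S^*X$ be the trapped set, the union of the bounded trajectories of the geodesic flow. Suppose $K$ is hyperbolic and has pure Minkowski dimension $1+2\delta$. Datchev and Dyatlov [DD, Theorem 2] proved that
$$N_{\rm loc}(T,R)\le C_R\,T^{\delta},\qquad\text{hence}\qquad N(T,A)\le C_A\,T^{1+\delta}.\tag{1.1}$$
Bounds of this kind go back to Sjöstrand [Sj]; see also [Zw1, GLZ, SZ2, NSZ2]. The *fractal Weyl conjecture* ([LSZ], [Zw2, Conjecture 5]) predicts that they are sharp for large $R$ and $A$.

### Previous results

To my knowledge, no Laplacian or Schrödinger operator with a hyperbolic trapped set was known to attain these bounds with non-integer $\delta$. The absence of sharp fractal lower bounds is noted in [DD, NSZ2]. The following was known.

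- Sharpness holds in examples with integer $\delta$, such as a single closed orbit [GS] or a cocompact Fuchsian group acting on $\mathbb H^3$ [DD].
- Nonnenmacher and Zworski [NZ] proved a fractal Weyl law for the Walsh model, an exactly solvable family of matrices.
- For convex co-compact hyperbolic surfaces, Guillopé and Zworski [GZ] proved $N(T,A_\epsilon)=\Omega(T^{1-\epsilon})$. Jin and Tao [JT] proved a sublinear lower bound for Axiom A flows. Jakobson and Naud [JN] obtained lower bounds on local densities that involve $\delta$ but do not match (1.1).
- In shallow strips the upper bound can be improved [Na, Dy, R1, R2]. Examples where bounds of fractal Weyl type are not attained appear in [BFRZ].

### The new result

Let $X=\mathbb R_r\times(\mathbb R/\mathbb Z)_\theta$, with the hyperbolic metric $g_0=dr^2+\cosh^2r\,d\theta^2$.

**Theorem.** *For every $\delta\in(0,1)$ there is a $C^\infty$ metric $g$ on $X$, equal to $g_0$ outside four small discs and arbitrarily $C^1$-close to $g_0$, whose trapped set is hyperbolic of pure dimension $1+2\delta$, and which has the following properties.*

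**(a)** *There are $R_0,c>0$, $\rho\in(0,1)$ and an interval $I\subset(0,\infty)$ of positive length such that $N_{\rm loc}(T,R_0)\ge cT^\delta$ for all large $T\in\bigcup_n\rho^{-n}I$. For every $A\ge R_0$ and all large $T$,*
$$N(T,A)\asymp T^{1+\delta}.$$

**(b)** *If $\delta<\delta_0$, where $\delta_0>0$ is an absolute constant, then for every $R\ge R_0$ and all large $T$,*
$$N_{\rm loc}(T,R)\asymp T^\delta .$$

This settles the sharpness of (1.1) for every $\delta\in(0,1)$. The metrics are specially constructed and have variable curvature. I do not prove the conjecture for surfaces of constant curvature.

### Method

The starting point is Weich's idea [We]. When the branches of a transfer operator contract strongly, only the leading Taylor coefficients matter, and the Fredholm determinant reduces to that of an explicit finite matrix. In [We] and its sequels [LMPT, Ta] this describes a bounded range of frequencies on any one surface.

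We apply the same truncation after recoding the dynamics by words of length $n\asymp\log T$. The matrix then has size $\asymp T^\delta$. If the expansion rate is constant, the truncation error is small in operator norm uniformly in $n$, so one fixed surface works as $T\to\infty$. The resulting matrices resemble the Walsh model [NZ] and the baker's maps with special alphabets studied by Dyatlov and Jin [DJ].

Section 2 proves the truncation estimates. Section 3 builds a metric with an exactly affine horseshoe. Section 4 reduces its resonances to a determinant, and Section 5 counts the zeros of that determinant.

### Notation

Throughout, $q\ge2$ is even and $0<\rho\le10^{-3}/q$. For $0\le j<q$ put
$$\sigma_j=(-1)^{j+1},\qquad \gamma_j(x)=j+\sigma_j\rho x .$$
The Cantor set $\mathcal C=\bigsqcup_j\gamma_j\mathcal C\subset[-1,q]$ contains $0$ and has dimension $\delta=\log q/\log(1/\rho)$. Near $\mathcal C\times\mathcal C$ define the horseshoe map
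$$\kappa(\gamma_j(x),\xi)=(x,\gamma_j(\xi)).$$

## 2. Taylor truncation

Let $\mathcal H$ be the Hilbert space of functions on $\mathbb R$ with norm
$$\|f\|^2=\sum_{l=0}^3\int|f^{(l)}(Y)|^2\langle Y\rangle^{-6}\,dY .$$
Then $\|f\|_{C^2[-1,1]}\le C\|f\|$. For $m=0,1,2$, let $\Pi_mf$ be the Taylor polynomial of $f$ at $0$ of degree $<m$. Let $\mathsf D_\rho f(Y)=f(\rho Y)$. For all $0<\rho\le1$,
$$\|\mathsf D_\rho(1-\Pi_m)\|\le C\rho^m.\tag{2.1}$$
Indeed, let $\Pi_mf=0$. On $|Y|\le1/\rho$, Taylor's formula bounds the derivatives of $\mathsf D_\rho f$ of order at most two by $C\rho^m\langle Y\rangle^2\|f\|$. By a change of variables, the remaining parts of $\|\mathsf D_\rho f\|^2$ are $O(\rho^5)\|f\|^2$.

For real $\phi$ define $V^\phi:\mathcal H^q\to\mathcal H^q$ by
$$(V^\phi f)_b(Y)=G(b+\sigma_bY),\qquad G(y)=\sum_{a=0}^{q-1}e^{i\phi ay}f_a(\rho y).\tag{2.2}$$
The projections $\Pi_m$ act componentwise on $\mathcal H^q$.

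Call a compact set $\Phi\subset(0,\infty)$ **$\varepsilon$-dominated** if there are $\Pi\in\{\Pi_1,\Pi_2\}$, $s>0$ and $B\ge1$ such that, for $|\phi|\in\Phi$ and $v\in\operatorname{Ran}\Pi$,
$$\|\Pi V^\phi v\|\ge s\|v\|,\qquad \|V^\phi v\|\le B\|\Pi V^\phi v\|,\qquad \|V^\phi(1-\Pi)\|\le\varepsilon s/B .\tag{2.3}$$

**Lemma 1.** *Fix $\varepsilon>0$.*

*(a) If $q\rho$ is small enough, depending only on $\varepsilon$, then some closed interval around $2\pi/q$ is $\varepsilon$-dominated.*

*(b) For $q=2$ there is $C_0>1$ such that, for all small $\rho$, both $[C_0\rho,1]$ and $[1,C_0]$ are $\varepsilon$-dominated.*

*Proof.* By complex conjugation it suffices to treat $\phi>0$.

(a) Take $\Pi=\Pi_1$ and $\phi\in[1/q,7/q]$. All constants here are absolute. We have
$$\|V^\phi f\|^2=\sum_{l\le3}\int|G^{(l)}|^2\,w\,dy,\qquad w(y)=\sum_b\langle y-b\rangle^{-6}.$$
Here $w\le C$ everywhere, and $w\le Cq\langle y\rangle^{-6}$ for $|y|\ge2q$. Orthogonality over a period gives
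$$\int_{|y|\le2q}\Big|\sum_a c_ae^{i\phi ay}\Big|^2dy\le Cq\sum_a|c_a|^2.\tag{2.4}$$
For constant $v$, use (2.4) on $|y|\le2q$ and Cauchy–Schwarz elsewhere. Since $|\phi a|\le7$, this gives $\|V^\phi v\|\le C\sqrt q\,\|v\|$.

Now let $f(0)=0$. By Cauchy–Schwarz and (2.1), the region $|y|\ge2q$ contributes at most $Cq^2\rho^2\|f\|^2$ to $\|V^\phi f\|^2$. On $|y|\le2q$, Cauchy–Schwarz gives the same bound for the terms in which a derivative falls on $f_a(\rho y)$. In the other terms write $f_a(\rho y)=\int_0^{\rho y}f_a'$. By Minkowski's inequality and (2.4), their $L^2$ norm is at most
$$C\sqrt q\int_{|t|\le2q\rho}\Big(\sum_a|f_a'(t)|^2\Big)^{1/2}dt\le Cq^{3/2}\rho\,\|f\|.$$
Hence $\|V^\phi(1-\Pi)\|\le Cq^{3/2}\rho$.

On constants, $\Pi V^\phi$ is the matrix $(e^{i\phi ab})$. At $\phi=2\pi/q$ this is $\sqrt q$ times a unitary matrix. So for $\phi$ near $2\pi/q$ and $q\rho$ small, (2.3) holds with $s=\sqrt q/2$ and $B=C$.

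(b) Write $V^\phi=H^\phi\mathsf D_\rho$. The operator $H^\phi$ is independent of $\rho$ and is bounded locally uniformly in $\phi$.

For $\phi\in[C_0\rho,1]$ take $\Pi=\Pi_1$. The least singular value of $\begin{pmatrix}1&1\\1&e^{i\phi}\end{pmatrix}$ is at least $\phi/3$. With absolute constants, we have $\|(1-\Pi)V^\phi v\|\le C\phi\|v\|$ for constant $v$, and $\|V^\phi(1-\Pi)\|\le C\rho$. So (2.3) holds with $s=C_0\rho/3$ and $B=C$, once $C_0$ is large. Fix such a $C_0$.

For $\phi\in[1,C_0]$ take $\Pi=\Pi_2$. We claim that $\Pi H^\phi$ is injective on $\operatorname{Ran}\Pi$. An element of its kernel is a pair of affine functions $p_0,p_1$ such that $p_0+e^{i\phi y}p_1$ has double zeros at $0$ and $1$. The second derivative of this function is $e^{i\phi y}p$, where $p=-\phi^2p_1+2i\phi p_1'$ is affine. It integrates to zero against $1$ and $y$ on $[0,1]$. But
$$\det\Big(\int_0^1y^{j+l}e^{i\phi y}dy\Big)_{j,l=0,1}=e^{i\phi}\,\frac{\phi^2-4\sin^2(\phi/2)}{\phi^4}\ne0 .$$
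So $p=0$, and then $p_1=p_0=0$.

By compactness of $[1,C_0]$, for $v\in\operatorname{Ran}\Pi$ we get
$$\|\Pi V^\phi v\|\asymp\|V^\phi v\|\asymp\|\mathsf D_\rho v\|\ge c\rho\|v\|.$$
Also $\|V^\phi(1-\Pi)\|\le C\rho^2$ by (2.1). The constants depend only on $C_0$, so (2.3) holds for small $\rho$. ∎

## 3. A metric with an affine horseshoe

**Proposition 2.** *Given $q,\rho$ and $\eta>0$, there are $\rho_*\in(0,\eta)$, $\vartheta\neq0$ and a smooth metric $g$ with the following properties. The metric is $\eta$-close to $g_0$ in $C^1$ and equals $g_0$ outside four discs in $\{|r|<1/2\}$. Its trapped set $K$ has a cross-section $\Sigma=\Sigma_1\sqcup\dots\sqcup\Sigma_4$. Each $\Sigma_\iota$ is an open square in coordinates $(x,\xi)$ in which the symplectic form is $\vartheta\,d\xi\wedge dx$, and:*

1. *For $\iota=1,2$, $K\cap\overline\Sigma_\iota=\mathcal C\times\mathcal C$, and near this set the return map is $\kappa$.*
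2. *For $\iota=3,4$, $K\cap\overline\Sigma_\iota=\{0\}$, and near $0$ the return map is $(x,\xi)\mapsto(x/\rho_*,\rho_*\xi)$.*
3. *The return time satisfies $|t_+-1|<\eta$ near $K\cap\Sigma$.*

We first produce this dynamics from a recurrence of Hénon type. We then realize the recurrence exactly by four thin lenses.

### 3.1. The recurrence

**Lemma 3.** *There are smooth functions $F_i=F_{i+4}$ on $\mathbb R$, with $F_i(u)/u\ge3$ for large $|u|$, with the following property. For the recurrence*
$$u_{i-1}+u_{i+1}=F_i(u_i),\tag{3.1}$$
*the initial values $(u_0,u_1)$ of bounded solutions form, in suitable linear coordinates, the set $\mathcal C\times\mathcal C$ together with one point outside $[-2,q+1]^2$. The map $(u_0,u_1)\mapsto(u_4,u_5)$ equals $\kappa$ near $\mathcal C\times\mathcal C$. Near the extra point it is affine with eigenvalues $\rho_*^{\pm1}$, where $\rho_*>0$ can be made arbitrarily small.*

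*Proof.* Put $L=100q$ and $L'=L(1+\rho^2)$, so that $L\rho\le1/10$. Put $p_*=-100Lq$, and for $0\le j<q$,
$$p_j=\frac{Lj}{1+\sigma_j\rho},\qquad \alpha_j=1-\sigma_jL\rho,\qquad k_j=\frac{\sigma_j\alpha_j^2}{L\rho}.$$
Choose a smooth $\chi:\mathbb R\to[0,1]$ supported in $[-40,40]$, equal to $1$ on $[-20,20]$, with $|\chi'|\le1/10$. Set
$$\alpha(t)=t-\sum_j\sigma_jL\rho\,(t-p_j)\,\chi\big((t-p_j)/q\big).$$
The summands have disjoint supports. So $\frac12\le\alpha'\le2$ and $|\alpha(t)-t|\le4q$.

Let $I_j=\{m:|k_j(m-p_j)|\le13q\}$. Since $|k_j|\ge8$, we have $I_j\subset[p_j-2q,p_j+2q]$. For a large number $\Lambda>14q$, choose a smooth function $\Psi$ such that:

- $\Psi(m)=k_j(m-p_j)$ on $I_j$;
- $13q\le|\Psi|\le14q$ between consecutive intervals $I_j$;
- $\Psi\ge13q$ on $[p_*+1,\min I_0]$ and on $[\max I_{q-1},\infty)$;
- $\Psi(m)=\Lambda(m-p_*)$ for $m\le p_*+1$, and $\Psi(m)=10m$ for $m\ge Lq$.

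This is possible because the slopes $k_j$ alternate in sign, with $k_0<0<k_{q-1}$. Define
$$F_0(u)=\tfrac14(2+L')u,\qquad F_1(u)=F_3(u)=\alpha^{-1}(4u),\qquad F_2=\tfrac14(2\alpha+\Psi).$$
These have the required growth.

Write $v_n=u_{4n}$ and $m_n=u_{4n+2}$. The equations (3.1) with odd $i$ say that $4u_{4n+1}=\alpha(m_n+v_n)$ and $4u_{4n+3}=\alpha(m_n+v_{n+1})$. The remaining equations become
$$\Psi(m_n)=\alpha(m_n+v_n)+\alpha(m_n+v_{n+1})-2\alpha(m_n),\tag{3.2}$$
$$(2+L')v_n=\alpha(m_{n-1}+v_n)+\alpha(m_n+v_n).\tag{3.3}$$
In particular,
$$|L'v_n-m_{n-1}-m_n|\le8q.\tag{3.4}$$

Consider a bounded solution, and let $\bar m=\sup m_n$. If $\bar m>Lq$, then (3.2) and (3.4) give $\Psi(m_n)\le(8\bar m+32q)/L<\bar m$ for all $n$. This contradicts $\Psi(m)=10m$ for $m\ge Lq$. So $\bar m\le Lq$, whence $v_n\le3q$ and $\Psi(m_n)\le12q$.

Each $m_n$ therefore lies either in $(-\infty,p_*+1]$ or in $[\min I_0,\max I_{q-1}]$. Suppose $m_n$ lies in the second interval and a neighbour lies in the first. By (3.4), one of $v_n,v_{n+1}$ is at most $-49q$. Then (3.2) gives $\Psi(m_n)\le-49q/2+6q<-14q$, which is impossible. So all $m_n$ lie in the same interval.

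*First interval.* Here $\alpha$ is the identity at all relevant points, and
$$m_{n-1}+2m_n+m_{n+1}=L'\Lambda(m_n-p_*).$$
The only bounded solution is the constant $p_*L'\Lambda/(L'\Lambda-4)<p_*$. It has $v_n<-100q$. Its multipliers satisfy $\rho_*+\rho_*^{-1}=L'\Lambda-2$.

*Second interval.* Here $|v_n|\le3q$, so $|\Psi(m_n)|\le12q$. Thus $m_n\in I_j$ for some $j=j_n$, and $\alpha(t)=p_j+\alpha_j(t-p_j)$ at all points occurring in (3.2). That equation becomes $k_j(m_n-p_j)=\alpha_j(v_n+v_{n+1})$, which gives
$$4u_{4n+1}=p_j+v_n+\sigma_jL\rho\,v_{n+1},\qquad 4u_{4n+3}=p_j+v_{n+1}+\sigma_jL\rho\,v_n .$$
Define
$$\xi_n=v_n-\frac{4u_{4n+1}-v_n}{L},\qquad x_n=v_n-\frac{4u_{4n-1}-v_n}{L}.$$
Equation (3.3) says exactly that $x_n+\xi_n=(1-\rho^2)v_n$. So $(x_n,\xi_n)$ is an invertible linear function of $(u_{4n},u_{4n+1})$. Moreover,
$$\xi_n=v_n-\sigma_j\rho v_{n+1}-p_j/L,\qquad x_{n+1}=v_{n+1}-\sigma_j\rho v_n-p_j/L .$$
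After substituting $v_n=(x_n+\xi_n)/(1-\rho^2)$, these two equations are equivalent to
$$x_n=\gamma_j(x_{n+1}),\qquad \xi_{n+1}=\gamma_j(\xi_n).$$
Boundedness now forces $(x_n,\xi_n)\in\mathcal C\times\mathcal C$.

Conversely, let $(x_0,\xi_0)$ be near $\gamma_j\mathcal C\times\mathcal C$ and put $(x_1,\xi_1)=\kappa(x_0,\xi_0)$. The corresponding $v_0,v_1$ have modulus less than $3q$. So $m_0=p_j+\alpha_j(v_0+v_1)/k_j$ lies in $I_j$, and the computation can be reversed. ∎

### 3.2. The hyperbolic flow as a recurrence

Use the hyperboloid model in $\mathbb R^{2,1}$, with the form $-x_0^2+x_1^2+x_2^2$. The closed geodesic of $g_0$ lifts to $\mathsf c(t)=(\cosh t,\sinh t,0)$. An oriented geodesic is determined by its unit normal $\nu$, with $\nu=(0,0,1)$ for $\mathsf c$.

For $e\in\mathbb R^{2,1}$, the function $J_e=\langle\nu,e\rangle$ is the conserved momentum of a Killing field $Z_e$. With the Lorentzian cross product,
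$$|Z_e(P)|^2=\langle e,e\rangle+\langle e,P\rangle^2,\qquad \{J_e,J_{e'}\}=\pm J_{e\times e'}.$$

Put $\tau=\cosh\frac14$ and $e_i=(\cosh\frac i4,\sinh\frac i4,\tau_i)$, where $\tau_i=1$ for even $i$ and $\tau_i=\tau$ for odd $i$. The deck transformation sends $e_i$ to $e_{i+4}$. Write $J_i=J_{e_i}$ and $Z_i=Z_{e_i}$. On geodesics near $\mathsf c$ define
$$u_i=\log J_i\quad(i\text{ even}),\qquad u_i=J_i-\tau\quad(i\text{ odd}).$$
All $u_i$ vanish on $\mathsf c$.

For even $i$, the vector $e_i$ is null and orthogonal to $e_{i\pm1}$. So $e_i\times e_{i\pm1}$ is a nonzero multiple of $e_i$. It follows that **each bracket $\{u_i,u_{i+1}\}$ is a nonzero constant**.

For even $i$ we have $e_{i-1}+e_{i+1}=2\tau e_i$. For odd $i$, expanding $\langle\nu,\nu\rangle=1$ in the basis $e_{i-1},e_i,e_{i+1}$ gives $J_{i-1}J_{i+1}=J_i^2-\tau^2+1$. Therefore
$$u_{i-1}+u_{i+1}=f_i^0(u_i),\qquad f_i^0(u)=\begin{cases}2\tau(e^u-1),&i\text{ even},\\ \log(1+2\tau u+u^2),&i\text{ odd}.\end{cases}\tag{3.5}$$
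In both cases $(f_i^0)'(0)=2\tau>2$.

Finally, $|Z_i(\mathsf c(t))|^2=\tau_i^2+\sinh^2(t-\frac i4)$. So $Z_i$ is tangent to $\mathsf c$ at $P_i=\mathsf c(i/4)$, where its length along $\mathsf c$ has a strict minimum. In horocyclic coordinates for even $i$, and Fermi coordinates for odd $i$, we have near $P_i$
$$g_0=ds^2+G_0(s)^2d\varphi^2,\qquad Z_i=\partial_\varphi,\qquad G_0'>0 .$$

### 3.3. A thin lens

The next lemma uses Abel inversion, as in the classical design of Luneburg lenses.

**Lemma 4.** *For small $\mu>0$, let $\Theta_\mu$ be smooth and supported within $O(\mu)$ of $\tau_i$, with $\Theta_\mu'=O(1)$. There are smooth metrics $g_\mu$, equal to $g_0$ outside a prescribed disc about $P_i$ and tending to $g_0$ in $C^1$, with the following property. A geodesic in a fixed small neighbourhood of $\dot{\mathsf c}$ that enters the disc along a hyperbolic geodesic $\ell$ leaves it along $\exp\big(\Theta_\mu(J_i(\ell))Z_i\big)\ell$.*

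*Proof.* Consider a metric $ds^2+G(s)^2d\varphi^2$ with $G'>0$, and let $s(y)$ be the inverse function of $G$. By Clairaut's relation, a geodesic with momentum $J$ turns at $G=J$. Between its two crossings of a level $G=y_1$, the coordinate $\varphi$ increases by
$$2J\int_J^{y_1}\frac{s'(y)\,dy}{y\sqrt{y^2-J^2}}.\tag{3.6}$$
Let $s_0$ be the inverse of $G_0$, and put
$$\beta(y)=-\frac{y^2}{\pi}\int_y^\infty\frac{(\Theta_\mu(t)/t)'}{\sqrt{t^2-y^2}}\,dt,\qquad s_\mu(y)=s_0(y)-\int_y^\infty\beta .$$
Near $y=\tau_i$ the function $\beta$ is smooth and $O(\sqrt\mu)$. It vanishes for $y\ge\tau_i+C\mu$. So the inverse $G_\mu$ of $s_\mu$ tends to $G_0$ in $C^1$, and equals $G_0$ where $G_0\ge\tau_i+C\mu$. Since
$$\int_J^t\frac{y\,dy}{\sqrt{(y^2-J^2)(t^2-y^2)}}=\frac\pi2,$$
replacing $s_0$ by $s_\mu$ adds exactly $\Theta_\mu(J)$ to (3.6), for $y_1\ge\tau_i+C\mu$.

Set $g_\mu=g_0+\chi\,(G_\mu^2-G_0^2)\,d\varphi^2$, where $\chi$ is a fixed cutoff in the disc, equal to $1$ near $P_i$. For small $\mu$, geodesics close to $\mathsf c$ meet $\{G_0\le\tau_i+C\mu\}$ only where $\chi=1$, by the strict minimum at $P_i$. So the cutoff does not affect them. ∎

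### 3.4. Proof of Proposition 2

Take $F_i$ from Lemma 3, with $\rho_*<\min(\eta,\rho)$. Choose $U_0$ with $F_i(u)/u\ge3$ for $|u|\ge U_0$. Let $\chi\in C_c^\infty(\mathbb R;[0,1])$ equal $1$ near $[-U_0,U_0]$, and put
$$f_i^\mu(u)=\chi(u/\mu)\,\mu F_i(u/\mu)+\big(1-\chi(u/\mu)\big)f_i^0(u).$$
Then $f_i^\mu-f_i^0$ is supported in $|u|\le C\mu$ and has derivative $O(1)$.

The flow of $Z_i$ preserves $u_i$. It translates $u_{i+1}$ at the rate $\{J_i,u_{i+1}\}$, a nonvanishing function of $J_i$ alone. So Lemma 4 provides a lens at $P_i$ that adds $(f_i^\mu-f_i^0)(u_i)$ to $u_{i+1}$. Place these lenses in discs of radius less than $1/16$. They descend to four lenses on $X$ and define $g$.

The arc of a geodesic between lenses $i$ and $i+1$ has coordinates $(u_i,u_{i+1})$. By (3.5), the $g$-geodesics that stay near $\dot{\mathsf c}$ correspond exactly to the small solutions of
$$u_{i-1}+u_{i+1}=f_i^\mu(u_i).$$
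There are $c,c'>0$, independent of $\mu$, such that $f_i^\mu(u)/u\ge2+c$ for $\mu U_0\le|u|\le c'$. Evaluating the recurrence where $|u_i|$ is nearly maximal shows that $\sup|u_i|\le c'$ implies $\sup|u_i|\le\mu U_0$. In the same way, bounded solutions of (3.1) satisfy $\sup|u_i|\le U_0$. So the small solutions are exactly $\mu$ times the bounded solutions of (3.1).

For small $\mu$ the only other trapped geodesics are the time reversals of these. Indeed, convexity of the funnels confines trapped geodesics to $\{|r|\le1/2\}$. Since $g\to g_0$ in $C^1$, any limit of trapped geodesics is trapped for $g_0$, and so is the closed geodesic with one of its orientations.

Take the unit vectors near $\dot{\mathsf c}(1/8)$ based on $\{\theta=1/8\}$, with coordinates $(u_0,u_1)/\mu$. The symplectic form is constant in these coordinates. Lemma 3 gives $\Sigma_1=(-2,q+1)^2$, and a small square $\Sigma_3$ in suitably scaled eigencoordinates at the extra fixed point. Time reversal gives $\Sigma_2$ and $\Sigma_4$. It inverts the return map and changes the sign of the symplectic form, and exchanging $x$ with $\xi$ undoes both changes. Finally, $t_+\to1$ as $\mu\to0$. ∎

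The set $K$ is hyperbolic by properties 1 and 2. Its $\epsilon$-neighbourhood has volume $\asymp\epsilon^{2-2\delta}$, so it has pure dimension $1+2\delta$. Hence (1.1) applies to $g$.

## 4. From resonances to a determinant

Let $g$ be as in Proposition 2. Put $h=1/T$ and $\hbar=h/\vartheta$, and write $\operatorname{Op}(c)=c^w(x,\hbar D_x)$. Set
$$\lambda(\zeta)=h^{-1}\sqrt{1+2h\zeta}=T+\zeta+O(h),\qquad P(\zeta)=\tfrac{h^2}2\big(\Delta_g-\tfrac14-\lambda(\zeta)^2\big)=P(0)-h\zeta .$$
Let $\mathcal R(\zeta)$ be the continuation of $P(\zeta)^{-1}$ from $\operatorname{Im}\zeta>0$. Define
$$T_jf(x)=e^{ijx/\hbar}f(\gamma_jx).$$
The unitary operator $\rho^{1/2}T_j$ quantizes the $j$-th branch of $\kappa$.

**Proposition 5.** *For every $R$ and all small $h$ there is a holomorphic family $M(\zeta)$, $|\zeta|<R$, of operators on $L^2(\mathbb R)^4$, with kernels in the Schwartz class, such that:*

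*(i) A zero $\zeta_0$ of $\det(I-M)$ of order $l$ gives a resonance $\lambda(\zeta_0)$ of multiplicity at least $l$.*

*(ii) Up to a kernel that is $O(h^\infty)$ in the Schwartz class, $M=\bigoplus_\iota M^\iota$, where*
$$M^\iota=\sum_j\operatorname{Op}(c_j^\iota)T_j\quad(\iota=1,2),\qquad M^\iota=\operatorname{Op}(c^\iota)\mathsf D_{\rho_*}\quad(\iota=3,4).$$
*The symbols are holomorphic in $\zeta$ and bounded in $C_c^\infty$ uniformly in $h$. With $e_\pm=\exp(-\operatorname{Im}\zeta\pm\eta|\operatorname{Im}\zeta|)$,*
$$|c_j^\iota|\le\rho^{1/2}e_++O(h),\qquad |c^\iota|\le\rho_*^{1/2}e_++O(h),$$
*and $|c_j^\iota|\ge\rho^{1/2}e_--O(h)$ on $\mathcal C\times\gamma_j\mathcal C$.*

This is a variant of the reduction in [NSZ1]. We prove the form we need from elliptic regularity, propagation of singularities, and the following two known results. Here $\zeta$ is bounded, "tempered" means polynomially bounded in $1/h$, and WF is the semiclassical wave front set.

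**(F1) Non-trapping resolvents** (Vasy [Va, main theorem and §5]). On a non-trapping even asymptotically hyperbolic surface, the cut-off resolvent is holomorphic and tempered for small $h$. It is also outgoing. That is, for tempered $F$ supported in a fixed compact set, a point whose backward trajectory avoids that set is not in $\operatorname{WF}(\mathcal RF)$.

**(F2) Quantum monodromy** ([SZ1, §§3–4], [NSZ1, §4]). On a flow box $\{|t|<t_0\}\times\Sigma$ there is a microlocally unitary Fourier integral operator $U$ with $UP(0)=hD_tU$ microlocally. A microlocal solution of $P(\zeta)u=0$ there has the form $Uu=e^{i\zeta t}f(x)$. Continuing the solution to the next crossing of $\Sigma$ replaces $f$ by $\mathcal M(\zeta)f$. Here $\mathcal M(\zeta)$ is a holomorphic family of Fourier integral operators associated with the return map, $\mathcal M(0)$ is microlocally unitary, and $\mathcal M(\zeta)=\mathcal M(0)\operatorname{Op}(e^{i\zeta t_+}+O(h))$.

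*Proof of Proposition 5.* Let $X_1=\{|r|\le1\}$ and $X_2=\{|r|\le3\}$.

**Step 1: outgoing solutions.** Let $u=\mathcal R(\zeta)F$, where $F\in L^2(X_1)$ and $\zeta$ is not a pole. Suppose $F$ and $u|_{X_2}$ are tempered.

Complete the end $\{r\ge1\}$ to a rotationally symmetric plane whose circles have length with positive radial derivative. This plane is non-trapping. Let $\mathcal R_0$ be its resolvent. If $\chi$ is supported in $\{r>1\}$ and equals $1$ for $r\ge2$, then
$$\chi u=\mathcal R_0[P,\chi]u .$$
This holds for $\operatorname{Im}\zeta>0$ by uniqueness in $L^2$, and in general by continuation. The other end is treated in the same way. By (F1), $u$ is locally tempered, and $\operatorname{WF}(u)$ contains no point whose backward trajectory stays in $\{|r|>2\}$.

**Step 2: cutting the trapped trajectories.** Let $\mathcal N_b\subset\Sigma$ be the set where both $x$ and $\xi$ are within distance $b$ of $\mathcal C$. On $\Sigma_3$ and $\Sigma_4$ replace $\mathcal C$ by $\{0\}$.

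A trajectory segment whose endpoints are close enough to $K$ stays close to $K$. Otherwise a limit of such segments would give a trapped point outside $K$. Near $K$, each return multiplies the distance for $x$ by at least $1/\rho$ and the distance for $\xi$ by at most $\rho$. We can therefore fix $b$ so small that the following holds.

$(*)$ *If a segment has both endpoints in $\mathcal N_b$, its successive crossings of $\Sigma$ are related by the affine return maps, and all intermediate crossings lie in $\mathcal N_{b/4}$.*

Let $Q=\operatorname{Op}(\psi)$, where $0\le\psi\le1$, $\operatorname{supp}\psi\subset\mathcal N_b$, and $\psi=1$ on $\mathcal N_{b/2}$. Choose $\beta_-\in C_c^\infty(-t_0,0)$ and $\beta_+\in C_c^\infty(0,t_0/2)$, each with integral $1$. Take the kernel of $U$ supported over $X_1$, and define
$$R_+u=Q\int\beta_-(t)e^{-i\zeta t}(Uu)(t,\cdot)\,dt,\qquad R_-f=\tfrac hi\,U^*\big(e^{i\zeta t}\beta_+(t)Qf\big),\qquad \widetilde P=P+R_-R_+ .$$

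Suppose $u$ and $f$ are tempered and $\widetilde Pu=R_-f+O(h^\infty)$. Microlocally in the flow box, $v=e^{-i\zeta t}Uu$ solves $\partial_tv=\beta_+Q(f-R_+u)$. So $v$ equals some $f^-(x)$ for $t<0$ and some $f^+(x)$ for $t>t_0/2$, and microlocally
$$R_+u=Qf^-,\qquad f^+=(1-Q^2)f^-+Qf.\tag{4.1}$$
Outside $\operatorname{supp}\beta_+\times\mathcal N_b$ we have $Pu=0$ microlocally.

**Step 3: $\widetilde P$ has a tempered inverse.** We claim that for some $C$, all small $h$, and all $u=\mathcal R(\zeta)F$ with $F\in L^2(X_1)$ and $\zeta$ not a pole,
$$\|u\|_{L^2(X_2)}\le h^{-C}\|\widetilde Pu\|_{L^2}.\tag{4.2}$$

If not, there is a sequence with $h\to0$, $\|u\|_{L^2(X_2)}=1$ and $\widetilde Pu=O(h^\infty)$. Then $F=\widetilde Pu-R_-R_+u$ is tempered, so Steps 1 and 2 apply with $f=0$.

The set $\operatorname{WF}(u)$ lies in $S^*X$ and is invariant under the backward flow. This holds inside the flow box too, because there $v=f^--(\int_{-\infty}^t\beta_+)Q^2f^-$. A backward trajectory either escapes or converges to $K$. Step 1 excludes the first case. In the second case the trajectory crosses $\mathcal N_{b/4}$, where $f^+$ vanishes microlocally by (4.1). So $\operatorname{WF}(u)$ is empty, contradicting $\|u\|_{L^2(X_2)}=1$. This proves (4.2).

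Away from the poles, $I+R_-R_+\mathcal R$ is a compact perturbation of the identity on $L^2(X_1)$. It is injective by (4.2), hence invertible. The operator
$$\widetilde{\mathcal R}=\mathcal R(I+R_-R_+\mathcal R)^{-1}:L^2(X_1)\to L^2(X_2)$$
has norm at most $h^{-C}$, so its singularities are removable. Define
$$M=R_+\widetilde{\mathcal R}R_-.$$
The identity $\widetilde{\mathcal R}=\mathcal R-\mathcal RR_-R_+\widetilde{\mathcal R}$ gives
$$(I+R_+\mathcal RR_-)(I-M)=I.\tag{4.3}$$

**Step 4: proof of (i).** Consider the principal parts at $\zeta_0$ of $(I-M)^{-1}f(\zeta)$, for all holomorphic $f$. By the Gohberg–Sigal factorization [DZ, Appendix C], they form a space of dimension $l$. By (4.3), the principal parts of $\mathcal R(\zeta)F(\zeta)$, for holomorphic $F$ with values in $L^2(X_1)$, form a space of dimension at least $l$.

Such a principal part $\sum_{j\ge1}u_j(\zeta-\zeta_0)^{-j}$ satisfies $hu_{j+1}=P(\zeta_0)u_j$. It is therefore determined by $u_1$. Let $A_j$ be the coefficient of $(\zeta-\zeta_0)^{-j}$ in $\mathcal R$. These operators have finite rank, and $hA_{j+1}=A_jP(\zeta_0)$ on $C_c^\infty$ for $j\ge1$. So $\operatorname{Ran}A_j\subset\operatorname{Ran}A_1$, and $u_1\in\operatorname{Ran}A_1$. Hence $\operatorname{rank}A_1\ge l$.

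**Step 5: proof of (ii).** Let $\|f\|\le1$ and $u=\widetilde{\mathcal R}R_-f$. By continuity we may assume that $\zeta$ is not a pole of $\mathcal R$. By (4.1), $Mf=Qf^-+O(h^\infty)$.

Let $\Omega\subset\Sigma$ be the set of points whose trajectory crossed $\mathcal N_b$ at some strictly earlier time. The backward trajectory of a point outside $\Omega$ escapes, and $Pu=0$ microlocally along it. So $\operatorname{WF}(f^-)\subset\Omega$.

We show that $f^-=\mathcal MQf$ microlocally near each $p\in\mathcal N_b$. If $p\notin\Omega$, both sides vanish near $p$. If $p\in\Omega$, let $p'$ be the preceding crossing. By (F2) and (4.1), near $p$,
$$f^-=\mathcal M\big(Qf+(1-Q^2)f^-\big).$$
The term $(1-Q^2)f^-$ vanishes near $p'$, because either $p'\notin\Omega$, or $p'\in\mathcal N_{b/4}$ by $(*)$.

Thus $M=Q\mathcal MQ+O(h^\infty)$. Both operators have a factor $Q$ on each side, so the error is $O(h^\infty)$ in every Schwartz seminorm. On the $j$-th branch, $Q\mathcal MQ\,(\rho^{1/2}T_j)^{-1}$ is associated with the identity map and is therefore pseudodifferential. By (F2), the modulus of its symbol is $e^{-t_+\operatorname{Im}\zeta}$ times two values of $\psi$, up to $O(h)$. The same argument applies on $\Sigma_3$ and $\Sigma_4$ with $\rho_*^{1/2}\mathsf D_{\rho_*}$. This gives (ii). ∎

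## 5. Counting zeros

**Proposition 6.** *There is an absolute constant $\varepsilon>0$ with the following property. Let $\Phi$ be $\varepsilon$-dominated, and let $g$ be given by Proposition 2 with $\eta$ small enough, depending on $q,\rho,\Phi$. Then there are $R,c>0$ such that $\det(I-M(\zeta))$ has at least $cq^n$ zeros in $|\zeta|<R$, whenever $h$ is small and $n$ is an integer with $\rho^{n-1}/|\hbar|\in\Phi$.*

*Proof.* Put $\phi=\rho^{n-1}/\hbar$. Below, $C$ denotes absolute constants, and $o(1)$ refers to $h\to0$, uniformly for bounded $\zeta$.

**Step 1: recoding.** Write $M=\sum_{j=0}^{q-1}M_j$. On the components $\iota=1,2$ take $M_j=\operatorname{Op}(c_j^\iota)T_j$. Put the components $\iota=3,4$ and the $O(h^\infty)$ remainder into $M_0$.

Let $k=\lfloor n/2\rfloor$. Define a block operator $\widehat M$, indexed by words $w=a_1\cdots a_n$ in the letters $0,\dots,q-1$, as follows. If $w=au$ and $w'=ub$, where $a,b$ are letters, put $\widehat M_{w'w}=M_{a_{k+1}}$. All other blocks are zero.

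Closed paths of length $l$ through these words correspond bijectively to $l$-periodic sequences of letters. Hence $\operatorname{tr}\widehat M^l=\operatorname{tr}M^l$ for every $l\ge1$, and
$$\det(I-\widehat M)=\det(I-M).\tag{5.1}$$

**Step 2: rescaling each copy.** Put
$$\gamma_w^+=\gamma_{a_{k+1}}\circ\cdots\circ\gamma_{a_n},\qquad \gamma_w^-=\gamma_{a_k}\circ\cdots\circ\gamma_{a_1},\qquad (x_w,\xi_w)=(\gamma_w^+(0),\gamma_w^-(0)).$$
On the components $\iota=1,2$, conjugate the copy $w$ by
$$S_wf(Y)=e^{-i\xi_wx/\hbar}f(x)\big|_{x=\gamma_w^+(Y/\rho)} .$$
On the components $\iota=3,4$ use $f\mapsto f(\sqrt h\,Y)$. Keep the name $\widehat M$ for the conjugated operator, and let it act on the orthogonal sum of $4q^n$ copies of $\mathcal H$. All kernels lie in the Schwartz class. So traces are unchanged and (5.1) still holds. The remainder is still $O(h^\infty)$.

Let $w=au$, $w'=ub$ and $j=a_{k+1}$. Then $\gamma_j\gamma_{w'}^+=\gamma_w^+\gamma_b$ and $\gamma_j\gamma_w^-=\gamma_{w'}^-\gamma_a$. Put $y=b+\sigma_bY$ and $x=\gamma_{a_{k+2}}\circ\cdots\circ\gamma_{a_n}(y)$. Direct substitution gives
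$$S_{w'}T_jS_w^{-1}F(Y)=\exp\Big(\frac i\hbar\big[(\gamma_j(\xi_w)-\xi_{w'})x+j\xi_w\big]\Big)F(\rho y).$$
Here $\gamma_j(\xi_w)-\xi_{w'}=a\rho^k\sigma_{a_2}\cdots\sigma_{a_{k+1}}$. Therefore
$$S_{w'}T_jS_w^{-1}F(Y)=\omega_w\,e^{i\sigma_u\phi ay}F(\rho y),\qquad \sigma_u=\sigma_{a_2}\cdots\sigma_{a_n},\tag{5.2}$$
where $|\omega_w|=1$ and $\omega_w$ does not depend on $b$.

Let $\mathbf V$ be the operator with blocks (5.2) on the components $\iota=1,2$. Up to the phases $\omega_w$ and permutations of the copies, it is a direct sum of the operators $V^{\pm\phi}$ of (2.2). Let $\Pi$ act as in (2.3) on each copy with $\iota=1,2$, and as zero for $\iota=3,4$. Then **$\mathbf V$ satisfies (2.3) with the same $s$ and $B$, for every $n$**. The rank $d$ of $\Pi$ is at least $2q^n$.

The operator $S_{w'}\operatorname{Op}(c_j^\iota)S_{w'}^{-1}$ is the Weyl quantization, in $(Y,D_Y)$, of
$$c_j^\iota\big(x_{w'}\pm\rho^{n-k-1}Y,\ \xi_{w'}\pm\phi^{-1}\rho^k\,\Xi\big).$$
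Both scale factors tend to zero with $h$. Apply the Calderón–Vaillancourt theorem after conjugating by the isomorphism $\langle D\rangle^3\langle Y\rangle^{-3}:\mathcal H\to L^2$. It bounds the norm of this operator on $\mathcal H$ by $C\sup|c_j^\iota|+o(1)$.

The difference between this operator and the scalar $c_j^\iota(x_{w'},\xi_{w'})$ tends to zero on each Schwartz function, uniformly in $w'$. By density, it tends to zero uniformly on compact subsets of $\mathcal H$. This applies to the components of $V^\phi v$ for $|\phi|\in\Phi$, $v\in\operatorname{Ran}\Pi$ and $\|v\|\le1$. Note also that $(x_{w'},\xi_{w'})\in\mathcal C\times\gamma_j\mathcal C$.

**Step 3: a finite determinant.** Write $z=\rho^{1/2}e^{-\operatorname{Im}\zeta}$, and work in the half-plane $\mathbb P=\{z<40/s\}$. Choose $A\ge1$ so that the lines $z=20/s$ and $z=40/s$ lie in $|\operatorname{Im}\zeta|<A$, and
$$\rho^{1/2}e^{-A}\sup_{|\phi|\in\Phi}\|V^\phi\|\le\varepsilon .$$
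Require $\eta\le1/(2A)$. By (2.1) with $m=0$, the part of $\widehat M$ with $\iota=3,4$ has norm at most $Cq\rho_*^{1/2}e^A+o(1)$ on $\mathbb P$. Since $\rho_*<\eta$, this is at most $\varepsilon/B$ if $\eta$ is small enough. These conditions on $\eta$ depend only on $q,\rho,\Phi$.

Put $W=\widehat M(1-\Pi)$. For $\zeta\in\mathbb P$ with $\operatorname{Im}\zeta\le A$, Proposition 5, Step 2 and (2.3) give
$$\|W\|\le C\varepsilon/B,\qquad \|\widehat M\Pi-\mathcal D\mathbf V\Pi\|=o(1).\tag{5.3}$$
Here $\mathcal D$ multiplies each copy by a scalar of modulus between $z/2$ and $2z$. For $\operatorname{Im}\zeta\ge A$ we have $\|\widehat M\|\le C\varepsilon$.

For small $\varepsilon$, therefore, $\|W\|\le1/2$ on $\mathbb P$, and
$$\det(I-\widehat M)=\det(I-W)\det(I-E),\qquad E=\Pi(I-W)^{-1}\widehat M\big|_{\operatorname{Ran}\Pi}.$$
The first factor does not vanish. So the zeros of $\det(I-M)$ in $\mathbb P$ are those of the $d\times d$ determinant $\det(I-E)$.

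On the line $z=20/s$, for $v\in\operatorname{Ran}\Pi$, (5.3) and (2.3) give
$$\|Ev\|\ge\|\Pi\widehat Mv\|-C\|W\|\,\|\widehat Mv\|\ge\big(\tfrac12-C\varepsilon\big)z\,\|\Pi\mathbf Vv\|-o(1)\|v\|\ge5\|v\|,$$
provided the absolute constant $\varepsilon$ is small. On this line every eigenvalue of $E$ has modulus at least $5$. For $\operatorname{Im}\zeta\ge A$ we have $\|E\|\le1/2$.

Consider the subharmonic function $u_h=d^{-1}\log|\det(I-E)|$. On any fixed bounded part of $\mathbb P$, for small $h$, we have shown that
$$u_h\le C',\qquad |u_h|\le\log2\ \text{ for }\operatorname{Im}\zeta\ge A,\qquad u_h\ge\log4\ \text{ for }z=20/s.\tag{5.4}$$
The constant $C'$ depends only on $q,\rho,\Phi$.

**Step 4: these bounds force zeros.** Suppose the proposition is false. Then for each integer $l$ there are arbitrarily small admissible $h$ with fewer than $d/l$ zeros in $|\zeta|<l$. Choose such an $h_l$, small enough that (5.4) holds on $\mathbb P\cap\{|\zeta|<l\}$.

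The functions $u_{h_l}$ are uniformly bounded above and do not tend to $-\infty$. By [Hö, Theorem 4.1.9], a subsequence converges in $L^1_{\rm loc}(\mathbb P)$ to a subharmonic function $u$, with $u\ge\limsup u_{h_l}$ pointwise along that subsequence. The measure $\Delta u_{h_l}$ is $2\pi/d$ times the counting measure of the zeros, so it tends to zero locally. Thus $u$ is harmonic, and it satisfies (5.4) on all of $\mathbb P$.

Harnack's inequality for $C'-u$ shows that $u$ is bounded on the closed half-plane $\{z\le20/s\}$. On the boundary of that half-plane, $u\ge\log4$. The minimum principle for bounded harmonic functions gives $u\ge\log4$ throughout it. This contradicts $u\le\log2$ for $\operatorname{Im}\zeta\ge A$. ∎

## 6. Proof of the Theorem

Fix $\varepsilon$ as in Proposition 6, and put $\rho=q^{-1/\delta}$. The condition on $h=1/T$ in that proposition reads
$$T\in|\vartheta|^{-1}\rho^{1-n}\Phi .\tag{6.1}$$
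It implies $q^n=\rho^{-n\delta}\asymp T^\delta$. If $\Phi$ is $\varepsilon$-dominated and $\eta$ is small, Propositions 5 and 6 therefore give
$$N_{\rm loc}(T,R_0)\ge cT^\delta,\qquad R_0=R+1,$$
for all large $T$ satisfying (6.1) for some $n$.

**(a)** Since $\delta<1$, we have $q\rho=q^{1-1/\delta}\to0$ as $q\to\infty$. Choose an even $q$ so large that Lemma 1(a) gives an $\varepsilon$-dominated interval $\Phi$. This proves the local lower bound, with $I=|\vartheta|^{-1}\Phi$.

For every large $T$, the set $\bigcup_n\rho^{-n}I$ contains an interval of length at least $cT$ inside $[cT,T/2]$. Centre $\asymp T$ disjoint discs of radius $R_0$ on this interval. Each contains at least $cT^\delta$ resonances, so $N(T,R_0)\ge cT^{1+\delta}$.

**(b)** For small $\delta$ take $q=2$ instead. By Lemma 1(b), both $[C_0\rho,1]$ and $[1,C_0]$ are $\varepsilon$-dominated. Choose $\eta$ small enough for both. Their union is $[C_0\rho,C_0]$, so every large $T$ satisfies (6.1) for one of them. Hence $N_{\rm loc}(T,R_0)\ge cT^\delta$ for all large $T$. This also gives (a) for the same metric.

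In both cases the matching upper bounds are (1.1). ∎
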